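\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exa}[equation]{Example}
\newtheorem{con}[equation]{Construction}
\setlist[enumerate,1]{label=(\arabic{*})}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ZZ}{\mathbb{Z}}
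\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Cat}{\mathrm{Cat}_k}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\ob}{ob}

\title{A complete obstruction to smooth categorical compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
	Kontsevich asked whether every dg category of finite type is a quotient of a smooth and proper
	one by a single object, and Efimov found counterexamples. We determine exactly when such a
	smooth compactification exists: the class of the diagonal bimodule in $K_0$ has to come from
	some smooth and proper category. Equivalently, the categories with a smooth compactification are
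	those which can be built from smooth and proper ones by finite colimits. We also determine
	which $K$-theoretic types of compactifications occur. As applications, we prove a cancellation
	theorem for compactifications and show that weak factorization fails for categorical
	compactifications of the affine line. The criterion holds over any commutative ring spectrum.
\end{abstract}

\tableofcontents

\section{Introduction}

By the theorems of Nagata and Hironaka, a smooth variety $U$ over a field of characteristic zero is
an open subset of a smooth proper variety $X$. The category $\Perf(U)$ is then the quotient of
$\Perf(X)$ by the complexes supported on the boundary, and these are generated by one object. This
description makes sense for an arbitrary $k$-linear stable $\infty$-category $\Cc$. A {\em smooth
compactification} of $\Cc$ is a functor
\[
	q\colon \X \longrightarrow \Cc,
\]
with $\X$ smooth and proper, which identifies $\Cc$ with the idempotent completion of the quotient
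of $\X$ by a single object. Compactifications are the means by which results on smooth and proper
categories, such as Hodge-to-de Rham degeneration, are brought to bear on non-proper ones.

A category with a smooth compactification is of finite type (also called homotopically finitely
presented) in the sense of \cite{TV07}. Kontsevich asked whether the converse holds. Efimov showed
that it does not \cite{Efi20b}, which leaves the problem of deciding which categories of finite type
can be compactified. In this article, we
\begin{itemize}
	\item solve this problem in terms of a single obstruction class in algebraic $K$-theory,
	\item show that the categories with a smooth compactification are closed under finite colimits,
	\item classify compactifications up to a natural $K$-theoretic equivalence relation,
	\item and deduce a cancellation theorem and the failure of weak factorization.
\end{itemize}
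We now describe these results more precisely.

\subsection{Existence of compactifications}

Let $\Cc$ be of finite type and put $\Cc^e = \Cc^{\op}\otimes\Cc$. The diagonal bimodule
$\Delta_{\Cc}$ is an object of $\Cc^e$. A functor $u\colon\T\to\Cc$ induces a homomorphism
$u_*\colon K_0(\T^e)\to K_0(\Cc^e)$. We let $K_0^{\mathrm{sp}}(\Cc^e)$ be the union of the images of
these homomorphisms, taken over all $u$ with $\T$ smooth and proper. It is a subgroup, and we define
\[
	\ob(\Cc) = [\Delta_{\Cc}] \in K_0(\Cc^e)/K_0^{\mathrm{sp}}(\Cc^e).
\]

\begin{thm*}[Theorem \ref{thm:criterion}]
	The following conditions on a small idempotent complete $k$-linear stable $\infty$-category
	$\Cc$ are equivalent:
	\begin{enumerate}
		\item $\Cc$ has a smooth compactification.
		\item $\Cc$ is obtained from smooth and proper categories by iterated finite colimits.
		\item $\Cc$ is of finite type and $\ob(\Cc)=0$.
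	\end{enumerate}
\end{thm*}

Note that the functor $u$ implicit in (3) is arbitrary. It need not be a localization, and its image
need not generate $\Cc$.

\subsection{Types of compactifications}

Let $u\colon\T\to\Cc$ and $v\colon\Sc\to\Cc$ be functors with smooth and proper sources. We call them
{\em $K$-equivalent} if each factors through the other at the level of Grothendieck groups of functor
categories (Definition \ref{defi:dominated}). The criterion above is a consequence of the following
sharper statement.

\begin{thm*}[Theorem \ref{thm:main}]
	Let $\Cc$ be of finite type. A functor $u\colon\T\to\Cc$ with smooth and proper source is
	$K$-equivalent to a smooth compactification of $\Cc$ if and only if $[\Delta_{\Cc}]$ lies in the
	image of $u_*\colon K_0(\T^e)\to K_0(\Cc^e)$.
\end{thm*}

Blow-ups at the boundary do not change the $K$-equivalence class of a compactification. In \S
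\ref{subsec:factorization} we use this to produce infinitely many compactifications of
$\Perf(\mathbb{A}^1)$, no two of which are connected by categorical blow-ups and blow-downs.

\subsection{Outline of the argument}

There are three steps. First, in \S \ref{sec:cells}, we attach cells whose shape is a smooth and
proper category $\T$: we kill a natural transformation between two functors out of $\T$. On a
compactification, this is implemented by a lax sum with $\T$, provided that the functors lift to the
compactification. In general they do not. The main point is that two auxiliary cells, which cancel
each other, enlarge the compactification so that a given functor does lift (Proposition
\ref{prop:lifting}). Second, another lax sum turns the identity in $K_0$ into an actual
factorization of $\Delta_{\Cc}$ through a smooth and proper category (\S \ref{subsec:factorizable}).
Third, a mapping torus argument compactifies the category obtained from $\Cc$ by adjoining an
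automorphism $t$ of the identity. The factorization of $\Delta_{\Cc}$ allows us to impose the
relation $t=1$ with a single cell (\S \ref{subsec:main}).

\subsection{Relations to previous work}

The closest earlier result is due to Efimov \cite{Efi23}. He shows that a dg category $\Cc$ of finite
type over a field has a compactification {\em with a full exceptional collection} if and only if
$[\Delta_{\Cc}]$ lies in the image of $K_0(\Cc^{\op})\otimes K_0(\Cc)$. The idea to treat the class of
the diagonal as an analog of Wall's finiteness obstruction \cite{Wal65}, by way of Thomason's theorem
on dense subcategories \cite{Tho97}, comes from that work. His condition is sufficient for the
existence of a compactification, but it is not necessary: it fails for $\Perf(E)$, where $E$ is an
elliptic curve. In the other direction, the counterexample in \cite{Efi20b} rests on a necessary
condition in characteristic zero, which concerns the Chern character of $[\Delta_{\Cc}]$. Our
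condition is both necessary and sufficient. Compactifications of derived categories of coherent
sheaves in characteristic zero were constructed geometrically in \cite{Efi20a}.

The mapping torus argument goes back to Mather \cite{Mat65}. Gluing as a source of smooth and proper
categories is developed in \cite{LS14,KL15,Orl16}. We need both the limit and the colimit description
of the gluing, and take these from the work of Christ, Dyckerhoff and Walde \cite{CDW23,CDW24}.

\section{Basic concepts}

\subsection{Linear stable \texorpdfstring{$\infty$}{infinity}-categories}\label{subsec:basic}

We fix a commutative ring spectrum $k$. A {\em category} is a small idempotent complete $k$-linear
stable $\infty$-category, and functors between categories are $k$-linear and exact. They form a
presentable closed symmetric monoidal $\infty$-category $\Cat$ with unit $\Perf(k)$ and internal hom
$\Fun(-,-)$. For a field $k$, this is the Morita theory of dg categories. Finite products and
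coproducts in $\Cat$ agree, and filtered colimits are computed on underlying $\infty$-categories. We
identify an object of a category $\A$ with a functor $\Perf(k)\to\A$. We refer to
\cite{BGT13,HSS17,Lur17,TV07} for the standard facts recalled in this section.

A functor $F\colon\A\to\B$ induces an adjunction
\[
	F_!\colon \Ind(\A)\longleftrightarrow\Ind(\B)\ {:}\, F^*
\]
in which both functors are $k$-linear and preserve colimits. We write $\Fun^L$ for the
$\infty$-category of $k$-linear colimit-preserving functors. We have
\[
	\Fun^L(\Ind(\A),\Ind(\B))\simeq\Ind(\A^{\op}\otimes\B).
\]
Thus $\A^e=\A^{\op}\otimes\A$ consists of the compact objects among the endofunctors of $\Ind(\A)$.
As a thick subcategory, it is generated by the functors $X\otimes\Hom(Y,-)$ with $X,Y\in\A$. The
diagonal $\Delta_{\A}$ is the identity of $\Ind(\A)$, and $\A$ is {\em smooth} if $\Delta_{\A}\in\A^e$.
The functor $\A^e\to\B^e$ induced by $F$ is $K\mapsto F_!KF^*$.

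A category is {\em of finite type} if it is a compact object of $\Cat$. Such a category is generated,
as a thick subcategory, by one object, since it is the filtered union of its subcategories with this
property. A category $\T$ is {\em smooth and proper} if it is dualizable in $\Cat$. In this case
$\Fun(\T,\B)\simeq\T^{\op}\otimes\B$ for all $\B$. In particular, $\T$ is of finite type and
\begin{equation}\label{eq:ind}
	\Fun^L(\Ind(\T),\Ind(\B))\simeq\Ind(\Fun(\T,\B)).
\end{equation}

\begin{defi}\label{defi:dominated}
	Let $u\colon\T\to\B$ and $v\colon\Sc\to\B$ be functors with smooth and proper sources. We write
	$v\preceq u$ if there is a functor $w\colon\Sc\to\T$ with
	\[
		[v]=[uw]\in K_0(\Fun(\Sc,\B)).
	\]
	We call $u$ and $v$ {\em $K$-equivalent}, and write $u\sim v$, if $v\preceq u$ and $u\preceq v$.
\end{defi}

Composition of functors is exact in each variable. Hence $\preceq$ is a preorder, and it is preserved
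by composing with any functor $\B\to\B'$. For functors $v_i\colon\Sc_i\to\B$, we denote by
$(v_1,\dots,v_n)$ the induced functor on $\Sc_1\times\dots\times\Sc_n$. It is a least upper bound of
the $v_i$ for the preorder $\preceq$.

\subsection{Localizations and compactifications}

For an object $X\in\A$, we let $\A/\langle X\rangle$ be the idempotent completion of the Verdier
quotient of $\A$ by the thick subcategory generated by $X$. It is the cofiber in $\Cat$ of
$X\colon\Perf(k)\to\A$. A functor of the form $p\colon\A\to\A/\langle X\rangle$ is called a {\em finite
localization}. For every $\D$, restriction along $p$ identifies $\Fun(\A/\langle X\rangle,\D)$ with the
full subcategory of $\Fun(\A,\D)$ of functors vanishing on $X$. The counit $p_!p^*\to\id$ is an
equivalence.

\begin{defi}
	A {\em smooth compactification}, or simply {\em compactification}, of $\B$ is a finite
	localization $q\colon\X\to\B$ with $\X$ smooth and proper. If one exists, we call $\B$ {\em
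	compactifiable}. A functor $F\colon\T\to\B$ {\em lifts along $q$} if $F\simeq q\widetilde F$ for
	some $\widetilde F\colon\T\to\X$.
\end{defi}

All stable subcategories are assumed full and closed under equivalences. A stable subcategory is
{\em dense} if every object of the ambient category is a retract of one of its objects.

\begin{thm}[{\cite[Theorem 2.1]{Tho97}}]\label{thm:thomason}
	Let $\A_0\subset\A$ be a dense stable subcategory. An object of $\A$ lies in $\A_0$ if and only if
	its class lies in the image of $K_0(\A_0)\to K_0(\A)$.
\end{thm}

\begin{lem}\label{lem:lifts}
	Let $q\colon\X\to\B$ be a compactification and let $\T$ be smooth and proper.
	\begin{enumerate}
		\item The functors which lift along $q$ form a dense stable subcategory of $\Fun(\T,\B)$. A
			functor $F\colon\T\to\B$ lifts if and only if $F\preceq q$.
		\item If $p\colon\B\to\B'$ is a finite localization, then $pq$ is a compactification.
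	\end{enumerate}
\end{lem}
\begin{proof}
	The functor $\Fun(\T,-)\simeq\T^{\op}\otimes-$ preserves cofibers. Therefore $\Fun(\T,\B)$ is the
	idempotent completion of a Verdier quotient of $\Fun(\T,\X)$. This gives the first claim of (1),
	and the second follows from Theorem \ref{thm:thomason}. For (2), write $\B=\X/\langle X\rangle$ and
	$\B'=\B/\langle Y\rangle$. By (1), we have $Y\oplus Y[1]\simeq q(Z)$ for some $Z\in\X$. Then
	$\B'\simeq\X/\langle X\oplus Z\rangle$.
\end{proof}

\subsection{Lax sums}\label{subsec:lax}

For a functor $w\colon\A\to\B$, let $\Sigma(w)$ be the category of triples
\[
	(a,b,\eta),\qquad a\in\A,\quad b\in\B,\quad \eta\colon w(a)\to b.
\]
It has projections $\pr_{\A}$ and $\pr_{\B}$, related by the transformation
$\eta\colon w\,\pr_{\A}\to\pr_{\B}$. Their left adjoints are
\[
	\iota_{\A}(a)=(a,w(a),\id),\qquad \iota_{\B}(b)=(0,b,0),
\]
and $\eta$ is the mate of the evident transformation $\nu\colon\iota_{\B}w\to\iota_{\A}$. There is a
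cofiber sequence of endofunctors
\begin{equation}\label{eq:sod}
	\iota_{\A}\pr_{\A}\longrightarrow\id\longrightarrow\iota_{\B}\cone(\eta).
\end{equation}

By construction, $\Sigma(w)$ is the lax limit of $w$. By lax additivity, see \cite[\S 2.4]{CDW23} and
\cite{CDW24}, the data $(\iota_{\A},\iota_{\B},\nu)$ also exhibit it as the lax colimit. This means
that, for every $\D$, restriction gives an equivalence
\begin{equation}\label{eq:laxcolim}
	\Fun(\Sigma(w),\D)\simeq
	\{(f_{\A}\colon\A\to\D,\ f_{\B}\colon\B\to\D,\ f_{\B}w\to f_{\A})\}.
\end{equation}
The cited statement concerns presentable $\infty$-categories, and applies to $\Sigma(w_!)$. The two
projections of $\Sigma(w_!)$ preserve colimits and are jointly conservative, so the objects
$\iota_{\A}(a)$ and $\iota_{\B}(b)$ are compact generators. By \eqref{eq:sod}, the thick subcategory
they generate is $\Sigma(w)$. Hence $\Sigma(w_!)\simeq\Ind(\Sigma(w))$, and \eqref{eq:laxcolim} follows
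by restricting to functors which preserve compact objects.

\begin{lem}\label{lem:laxsum}
	If $\A$ and $\B$ are smooth and proper, then so is $\Sigma(w)$. Moreover, every functor
	$f\colon\Sigma(w)\to\D$ satisfies $f\sim(f\iota_{\A},f\iota_{\B})$.
\end{lem}
\begin{proof}
	The first claim is well known, cf.\ \cite{LS14,Orl16}. In the present setting, it can be seen as
	follows. By \eqref{eq:laxcolim}, the category $\Fun(\Sigma(w),\D)$ is the lax sum of the
	restriction functor $\Fun(\B,\D)\to\Fun(\A,\D)$. This functor is $w^{\vee}\otimes\D$, where
	$w^{\vee}$ is the dual of $w$. Again by \eqref{eq:laxcolim}, lax sums commute with $-\otimes\D$.
	Thus the canonical functor $\Fun(\Sigma(w),\Perf(k))\otimes\D\to\Fun(\Sigma(w),\D)$ is an
	equivalence for all $\D$, so $\Sigma(w)$ is dualizable.

	The functor $(f\iota_{\A},f\iota_{\B})$ factors through $f$. Conversely, \eqref{eq:sod} shows that
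	its composite with $(\pr_{\A},\cone(\eta))\colon\Sigma(w)\to\A\times\B$ has the same class as $f$.
\end{proof}

\section{Cell attachments}\label{sec:cells}

\subsection{Killing a natural transformation}

\begin{con}\label{con:cell}
	Let $\T$ be smooth and proper, with generator $g$, and let $x\colon F\to G$ be a natural
	transformation of functors $\T\to\B$. Put $H=\cone(x)\colon\T\to\B$. We define
	\[
		\B/x=\Sigma(H)/\langle Z\rangle,\qquad
		Z=\cone\bigl(\iota_{\B}G(g)\longrightarrow\iota_{\B}H(g)\overset{\nu}{\longrightarrow}
		\iota_{\T}(g)\bigr),
	\]
	and denote by $j\colon\B\to\B/x$ the functor induced by $\iota_{\B}$.
\end{con}

By \eqref{eq:laxcolim}, a functor $\B/x\to\D$ consists of functors $\varphi\colon\B\to\D$ and
$a\colon\T\to\D$, together with a transformation $\varphi H\to a$, such that the composite $\varphi
G\to\varphi H\to a$ is an equivalence on $g$, and hence on all of $\T$. The space of functors $a$ with
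an equivalence $\varphi G\to a$ is contractible. The remaining datum is an extension of $\id_{\varphi
G}$ to $\varphi H$. We obtain the universal property
\begin{equation}\label{eq:cell}
	\Map(\B/x,\D)\simeq\{(\varphi\colon\B\to\D,\ \text{null homotopy of }\varphi x)\}.
\end{equation}
If $x\colon F[-1]\to G$ is the zero transformation, then a null homotopy of $\varphi x$ is a
transformation $\varphi F\to\varphi G$. In this case, the construction freely adjoins a
transformation $jF\to jG$.

\begin{lem}\label{lem:cell}
	In the situation of Construction \ref{con:cell}, let $q\colon\X\to\B$ be a compactification along
	which $\cone(x)$ lifts. Then $\B/x$ has a compactification $q'\sim(jq,jG)$.
\end{lem}
\begin{proof}
	Write $\B=\X/\langle X\rangle$ and $H\simeq q\widetilde H$. The category $\Sigma(\widetilde H)$ is
	smooth and proper by Lemma \ref{lem:laxsum}. Comparing the universal properties
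	\eqref{eq:laxcolim}, we find
	\[
		\Sigma(H)\simeq\Sigma(\widetilde H)/\langle\iota_{\X}(X)\rangle.
	\]
	By Lemma \ref{lem:lifts}, the composite $q'\colon\Sigma(\widetilde H)\to\Sigma(H)\to\B/x$ is a
	compactification. We have $q'\iota_{\X}\simeq jq$, and $q'\iota_{\T}\simeq jG$ by the choice of $Z$.
	The claim follows from Lemma \ref{lem:laxsum}.
\end{proof}

\subsection{Lifting functors to compactifications}

We now remove the lifting hypothesis from Lemma \ref{lem:cell}.

\begin{prop}\label{prop:lifting}
	Let $q\colon\X\to\B$ be a compactification and let $G\colon\T\to\B$ be any functor with $\T$
	smooth and proper. Then $\B$ has a compactification $q'\sim(q,G)$. In particular, both $q$ and $G$
	lift along $q'$.
\end{prop}
\begin{proof}
	Let $x\colon G\to G$ be the zero transformation. Its cone $G\oplus G[1]$ has class $0$, so it lifts
	along $q$ by Lemma \ref{lem:lifts}. By Lemma \ref{lem:cell}, the category $\B_1=\B/x$ has a
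	compactification $q_1\sim(jq,jG)$. It is obtained from $\B$ by freely adjoining a transformation
	\[
		y\colon jG[1]\longrightarrow jG.
	\]
	Since $jG\preceq q_1$, the functor $jG$ lifts along $q_1$, and hence so does $\cone(y)$. Let
	$j_1\colon\B_1\to\B_1/y$ be the canonical functor. A second application of Lemma \ref{lem:cell}
	gives a compactification
	\[
		q'\sim(j_1q_1,\ j_1jG)\sim(j_1jq,\ j_1jG)
	\]
	of $\B_1/y$. By \eqref{eq:cell}, the fiber of $\Map(\B_1/y,\D)\to\Map(\B,\D)$ over $\varphi$ is the
	space of transformations $\varphi G[1]\to\varphi G$ equipped with a null homotopy. This space is
	contractible, so $j_1j\colon\B\to\B_1/y$ is an equivalence.
\end{proof}

\begin{cor}\label{cor:cell}
	Let $q$ be a compactification of $\B$, let $\T$ be smooth and proper, and let $x\colon F\to G$ be a
	transformation of functors $\T\to\B$. Then $\B/x$ has a compactification $q'\sim(jq,jF,jG)$.
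\end{cor}
\begin{proof}
	Applying Proposition \ref{prop:lifting} twice, we find a compactification of $\B$ which is
	$K$-equivalent to $(q,F,G)$. The functors $F$ and $G$ lift along it, hence so does $\cone(x)$. Now
	apply Lemma \ref{lem:cell}.
\end{proof}

\begin{exa}\label{exa:finitecell}
	A {\em finite cell algebra} is an associative $k$-algebra obtained from $k$ by finitely many
	pushouts along the augmentations $T_k(k[n])\to k$, $n\in\ZZ$, of free algebras. A functor
	$\Perf(A)\to\D$ is an object $X\in\D$ together with a map of algebras $A\to\End(X)$. By
	\eqref{eq:cell}, attaching a cell to $A$ along an element $x$ of degree $n$ therefore replaces
	$\Perf(A)$ by $\Perf(A)/x$, where $x$ is regarded as a morphism $A[n]\to A$. By induction and
	Corollary \ref{cor:cell}, for every finite cell algebra $A$, the category $\Perf(A)$ has a
	compactification which is $K$-equivalent to the object $A\colon\Perf(k)\to\Perf(A)$. Over a field,
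	the existence of a compactification in this case is part of \cite{Efi23}.
\end{exa}

\subsection{Finite colimits}

\begin{prop}\label{prop:coeq}
	Let $f_1,f_2\colon\A\to\B$ be functors between categories with compactifications $q_{\A}$ and
	$q_{\B}$, and let $j\colon\B\to\M$ be their coequalizer in $\Cat$. Then $\M$ has a compactification
	\[
		q_{\M}\sim(jq_{\B},\ jf_1q_{\A}).
	\]
\end{prop}
\begin{proof}
	Put $F=f_1q_{\A}$ and $G=f_2q_{\A}$. A functor $\M\to\D$ is a functor $\varphi\colon\B\to\D$ with an
	equivalence $\varphi f_1\simeq\varphi f_2$. Restriction along $q_{\A}$ is fully faithful, so the
	latter is the same as an equivalence $\varphi F\simeq\varphi G$. Hence $\M$ is obtained from $\B$ by
	freely adjoining a transformation $y$ from $F$ to $G$, and then passing to the quotient by the
	value of $\cone(y)$ on a generator. By Corollary \ref{cor:cell} and Lemma \ref{lem:lifts}, it has a
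	compactification which is $K$-equivalent to $(jq_{\B},jF,jG)$. Finally, we have $jF\simeq jG$.
\end{proof}

\begin{cor}\label{cor:colimits}
	The compactifiable categories form the smallest full subcategory of $\Cat$ which contains the
	smooth and proper categories and is closed under finite colimits. In particular, they are of finite
	type.
\end{cor}
\begin{proof}
	A finite product of compactifications is a compactification, and finite products are coproducts.
	Together with Proposition \ref{prop:coeq}, this gives closure under finite colimits. Conversely,
	$\X/\langle X\rangle$ is the cofiber of a functor $\Perf(k)\to\X$. The last claim holds because
	compact objects are closed under finite colimits.
\end{proof}

\section{The obstruction class}

\subsection{Factorizable bimodules}\label{subsec:factorizable}

Let $F,G\colon\Sc\to\Cc$ be functors with $\Sc$ smooth and proper. The adjunction $G_!\dashv G^*$
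yields an equivalence
\begin{equation}\label{eq:mate}
	\Map(F_!G^*,K)\simeq\Map(F_!,KG_!),
\end{equation}
which is natural in $K\in\Fun^L(\Ind(\Cc),\Ind(\Cc))$. The object $F_!$ is compact by \eqref{eq:ind}.
Thus $F_!G^*$ is compact as well, that is, $F_!G^*\in\Cc^e$.

\begin{defi}
	Let $u\colon\T\to\Cc$ be a functor with $\T$ smooth and proper. An object of $\Cc^e$ is {\em
	$u$-factorizable} if it is equivalent to $F_!G^*$ for some smooth and proper category $\Sc$ and
	functors $F,G\colon\Sc\to\Cc$ with $F,G\preceq u$. We denote by $\K(u)\subset\Cc^e$ the full
	subcategory of $u$-factorizable objects.
\end{defi}

\begin{lem}\label{lem:cones}
	The subcategory $\K(u)\subset\Cc^e$ is stable and dense.
\end{lem}
\begin{proof}
	It contains $0$ and is closed under shifts. Let $F_i,G_i\colon\Sc_i\to\Cc$, for $i=1,2$, be as in
	the definition, and consider a morphism
	\[
		f\colon F_{1!}G_1^*\longrightarrow F_{2!}G_2^*.
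	\]
	By \eqref{eq:mate}, it corresponds to a morphism $F_{1!}\to F_{2!}G_2^*G_{1!}$. By \eqref{eq:ind},
	the functor $G_2^*G_{1!}$ is a filtered colimit of functors $w_!$ with $w\colon\Sc_1\to\Sc_2$. Since
	$F_{1!}$ is compact, our morphism factors as
	\[
		F_{1!}\xrightarrow{\ \beta\ }F_{2!}w_!\xrightarrow{\ F_{2!}\gamma_0\ }F_{2!}G_2^*G_{1!}
	\]
	for some $w$, some $\beta\colon F_1\to F_2w$, and some $\gamma_0\colon w_!\to G_2^*G_{1!}$. Denote the
	two transposes of $\gamma_0$ by
	\[
		\gamma\colon G_2w\longrightarrow G_1,\qquad \delta\colon w_!G_1^*\longrightarrow G_2^*.
	\]
	Then $f$ is the composite
	\begin{equation}\label{eq:factor}
		F_{1!}G_1^*\xrightarrow{\ \beta G_1^*\ }F_{2!}w_!G_1^*\xrightarrow{\ F_{2!}\delta\ }F_{2!}G_2^*.
	\end{equation}

	The category $\Sc=\Sigma(w)$ is smooth and proper. We define two functors $\Sc\to\Cc$. Using the
	lax colimit cone, let $G$ be the functor which corresponds to $(G_1,G_2,\gamma)$ under
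	\eqref{eq:laxcolim}. Using the lax limit cone, let
	\[
		F=\cone\bigl(F_1\pr_1\xrightarrow{\ \beta\,\pr_1\ }F_2w\,\pr_1\xrightarrow{\ F_2\eta\ }
		F_2\pr_2\bigr).
	\]
	Passing to right adjoints in $G\iota_i\simeq G_i$ shows that the components of $G^*$ are $G_1^*$ and
	$G_2^*$. Since $\eta$ is the mate of $\nu$ and $G\nu\simeq\gamma$, the structure morphism of $G^*$ is
	the mate of $\gamma$, which is $\delta$. In other words,
	\[
		G^*\simeq(G_1^*,G_2^*,\delta)\colon\Ind(\Cc)\longrightarrow\Sigma(w_!).
	\]
	It follows that $F_!G^*$ is the cone of \eqref{eq:factor}. We have $G\sim(G_1,G_2)\preceq u$ by
	Lemma \ref{lem:laxsum}, and $F\preceq u$ because $[F]=[F_2\pr_2]-[F_1\pr_1]$. Hence
	$\cone(f)\in\K(u)$.

	For $X,Y\in\Cc$, the objects $X\oplus X[1]$ and $Y\oplus Y[1]$ have class zero, so they define
	functors $F,G\colon\Perf(k)\to\Cc$ with $F,G\preceq u$. The object $X\otimes\Hom(Y,-)$ is a retract of
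	$F_!G^*$. The retracts of objects of $\K(u)$ thus form a thick subcategory containing the generators
	of $\Cc^e$, which proves density.
\end{proof}

\begin{prop}\label{prop:factorizable}
	An object $K\in\Cc^e$ is $u$-factorizable if and only if $[K]$ lies in the image of
	$u_*\colon K_0(\T^e)\to K_0(\Cc^e)$.
\end{prop}
\begin{proof}
	By Lemma \ref{lem:cones} and Theorem \ref{thm:thomason}, it suffices to show that the image of $u_*$
	is the set of classes of $u$-factorizable objects. The assignment $(F,G)\mapsto F_!G^*$ is exact in
	each variable (and contravariant in $G$), so $[F_!G^*]$ depends only on $[F]$ and $[G]$. If
	$[F]=[uF']$ and $[G]=[uG']$, we get
	\[
		[F_!G^*]=[u_!F'_!G'^*u^*]=u_*[F'_!G'^*].
	\]
	Conversely, every class in $K_0(\T^e)$ is represented by an object of $\T^e\simeq\Fun(\T,\T)$, say
	$w$. Its image under $u_*$ is the class of $(uw)_!u^*\in\K(u)$.
\end{proof}

Any two functors $u$ and $v$ factor through $(u,v)$, so the images of the homomorphisms $u_*$ form a
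directed family of subgroups.

\begin{defi}
	We denote the union of these subgroups by $K_0^{\mathrm{sp}}(\Cc^e)\subset K_0(\Cc^e)$. If $\Cc$ is
	smooth, its {\em obstruction class} $\ob(\Cc)$ is the image of $[\Delta_{\Cc}]$ in
	$K_0(\Cc^e)/K_0^{\mathrm{sp}}(\Cc^e)$.
\end{defi}

By Proposition \ref{prop:factorizable}, the subgroup $K_0^{\mathrm{sp}}(\Cc^e)$ consists of the classes
$[F_!G^*]$, where $F$ and $G$ are arbitrary functors with a common smooth and proper source.

A factorization of the diagonal allows us to describe natural transformations on $\Cc$ in terms of
natural transformations on a smooth and proper category:

\begin{lem}\label{lem:nat}
	Let $F,G\colon\Sc\to\Cc$ be as above and let $\varepsilon\colon F_!G^*\to\Delta_{\Cc}$ be an
	equivalence. Denote by $\alpha\colon F\to G$ its transpose under \eqref{eq:mate}. Then, for all
	$\varphi,\psi\colon\Cc\to\D$, the map
	\[
		\Phi\colon\Map(\varphi,\psi)\longrightarrow\Map(\varphi F,\psi G),\qquad
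		\theta\longmapsto\theta G\circ\varphi\alpha,
	\]
	is an equivalence.
\end{lem}
\begin{proof}
	The map $\Phi$ is the composite of the equivalences
	\[
		\Map(\varphi_!,\psi_!)\simeq\Map(\Delta_{\Cc},\varphi^*\psi_!)
		\xrightarrow{\ -\circ\varepsilon\ }\Map(F_!G^*,\varphi^*\psi_!)
		\simeq\Map(F_!,\varphi^*\psi_!G_!)\simeq\Map(\varphi_!F_!,\psi_!G_!).\qedhere
	\]
\end{proof}

\subsection{The mapping torus}

For a category $\Cc$, let $\Cc[t^{\pm1}]$ be the coequalizer of two copies of $\id_{\Cc}$. It comes
with a functor $\kappa\colon\Cc\to\Cc[t^{\pm1}]$ and an automorphism $t$ of $\kappa$, which induce an
equivalence
\begin{equation}\label{eq:laurent}
	\Map(\Cc[t^{\pm1}],\D)\simeq\{(\varphi\colon\Cc\to\D,\ \theta\in\Aut(\varphi))\}.
\end{equation}

\begin{prop}\label{prop:torus}
	Let $\Cc$ be of finite type. Then $\Cc$ is smooth, and $\Cc[t^{\pm1}]$ has a compactification
	$q_0\colon\X_0\to\Cc[t^{\pm1}]$ whose class in $K_0(\Fun(\X_0,\Cc[t^{\pm1}]))$ is zero.
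\end{prop}
\begin{proof}
	Choose a generator $g$ of $\Cc$. After replacing it by $g\oplus g[1]$, we may assume that $[g]=0$.
	Let $A=\End(g)$, so that $\Cc\simeq\Perf(A)$. For a $k$-algebra $R$, the space of algebra maps
	$A\to R$ is the fiber over $R$ of the evaluation map
	\[
		\Map(\Cc,\Perf(R))\longrightarrow\Map(\Perf(k),\Perf(R)).
	\]
	Both sides commute with filtered colimits in $R$. Hence $A$ is a compact $k$-algebra, and therefore
	a retract of a finite cell algebra $A'$ (cf.\ \cite{TV07}). Writing $\B=\Perf(A')$, we obtain functors
	\[
		\Cc\xrightarrow{\ i\ }\B\xrightarrow{\ r\ }\Cc,\qquad ri\simeq\id_{\Cc},\qquad r(A')\simeq g.
	\]
	By Example \ref{exa:finitecell}, there is a compactification $q_{\B}\sim A'$ of $\B$. Then
	$rq_{\B}\preceq g$, and $[g]=0$ implies $[rq_{\B}]=0$.

	The counit of the equivalence $ri$ factors as $r_!i_!i^*r^*\to r_!r^*\to\Delta_{\Cc}$. Thus
	$\Delta_{\Cc}$ is a retract of $r_!r^*\simeq(rq_{\B})_!(rq_{\B})^*\in\Cc^e$. This recovers the fact,
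	proved in \cite{TV07}, that $\Cc$ is smooth.

	Let $j\colon\B\to\M$ be the coequalizer of $\id_{\B}$ and $ir$. By Proposition \ref{prop:coeq}, it
	has a compactification $q_0\sim jq_{\B}$. For a category $\D$, consider the space of tuples
	\[
		(\varphi\colon\Cc\to\D,\quad\psi\colon\B\to\D,\quad\varphi\simeq\psi i,\quad\varphi r\simeq\psi).
	\]
	Using the first equivalence to eliminate $\varphi$, we identify it with the space of functors $\psi$
	with an equivalence $\psi ir\simeq\psi$, which is $\Map(\M,\D)$. Using the second to eliminate $\psi$,
	we identify it with the space of functors $\varphi$ with an equivalence $\varphi\simeq\varphi
	ri\simeq\varphi$, which is \eqref{eq:laurent}. These identifications are natural in $\D$. They
	give an equivalence $\M\simeq\Cc[t^{\pm1}]$ under which $j$ becomes $\kappa r$. Hence
	$q_0\sim\kappa rq_{\B}$, and so $[q_0]=0$.
\end{proof}

\subsection{The main theorem}\label{subsec:main}

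\begin{thm}\label{thm:main}
	Let $\Cc$ be of finite type and let $u\colon\T\to\Cc$ be a functor with $\T$ smooth and proper. The
	following are equivalent:
	\begin{enumerate}
		\item There is a smooth compactification $q$ of $\Cc$ with $q\sim u$.
		\item The class $[\Delta_{\Cc}]$ lies in the image of $u_*\colon K_0(\T^e)\to K_0(\Cc^e)$.
	\end{enumerate}
\end{thm}
\begin{proof}
	Assume (1). Then $\Delta_{\Cc}\simeq q_!q^*$ is $u$-factorizable, and (2) follows from Proposition
	\ref{prop:factorizable}.

	Assume (2). By Proposition \ref{prop:factorizable}, there are a smooth and proper category $\Sc$,
	functors $F,G\colon\Sc\to\Cc$ with $F,G\preceq u$, and an equivalence $F_!G^*\simeq\Delta_{\Cc}$. Let
	$\alpha\colon F\to G$ be its transpose. Consider the transformation
	\[
		x=tG\circ\kappa\alpha-\kappa\alpha\colon\ \kappa F\longrightarrow\kappa G
	\]
	of functors $\Sc\to\Cc[t^{\pm1}]$, and the canonical functor $j\colon\Cc[t^{\pm1}]\to\Cc[t^{\pm1}]/x$.

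	We claim that $j\kappa\colon\Cc\to\Cc[t^{\pm1}]/x$ is an equivalence. In the notation of Lemma
	\ref{lem:nat}, the functor corresponding to a pair $(\varphi,\theta)$ under \eqref{eq:laurent} sends
	$x$ to $\Phi(\theta)-\Phi(\id_{\varphi})$. By \eqref{eq:cell}, the fiber of
	\[
		\Map(\Cc[t^{\pm1}]/x,\D)\longrightarrow\Map(\Cc,\D)
	\]
	over $\varphi$ is therefore the fiber of
	\[
		\Aut(\varphi)\subset\Map(\varphi,\varphi)\xrightarrow{\ \Phi\ }\Map(\varphi F,\varphi G)
	\]
	over $\Phi(\id_{\varphi})$. The map $\Phi$ is an equivalence, and $\Aut(\varphi)$ is a union of
	components of $\Map(\varphi,\varphi)$ containing $\id_{\varphi}$. Hence this fiber is contractible,
	which proves the claim.

	Let $q_0$ be the compactification from Proposition \ref{prop:torus}. By Corollary \ref{cor:cell} and
	the claim, $\Cc$ has a compactification
	\[
		q_1\sim(jq_0,F,G).
	\]
	Since $[jq_0]=0$ and $F,G\preceq u$, we have $q_1\preceq u$. Proposition \ref{prop:lifting} now
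	provides a compactification $q\sim(q_1,u)\sim u$.
\end{proof}

\begin{thm}\label{thm:criterion}
	For a category $\Cc$, the following are equivalent:
	\begin{enumerate}
		\item $\Cc$ has a smooth compactification.
		\item $\Cc$ lies in the closure of the smooth and proper categories under finite colimits in
			$\Cat$.
		\item $\Cc$ is of finite type and $\ob(\Cc)=0$.
	\end{enumerate}
\end{thm}
\begin{proof}
	By Corollary \ref{cor:colimits}, conditions (1) and (2) are equivalent and imply that $\Cc$ is of
	finite type. The equivalence of (1) and (3) then follows from Theorem \ref{thm:main}.
\end{proof}

\begin{rem}
	The obstruction class can be nonzero, as the counterexample of \cite{Efi20b} shows. Since
	$K_0^{\mathrm{sp}}(\Cc^e)$ is defined by means of all smooth and proper categories, Theorem
	\ref{thm:criterion} does not give an algorithm for computing it. To prove that the class vanishes,
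	however, one only has to exhibit a single identity in $K_0$. We illustrate this below.
\end{rem}

\section{Examples}

From now on, $k$ is a field of arbitrary characteristic.

\subsection{Homotopy orbits}

\begin{exa}
	Let $\Gamma$ be a group whose classifying space is homotopy equivalent to a finite CW complex, and
	let $\Gamma$ act on a compactifiable category $\B$. The homotopy orbit category $\B_{h\Gamma}$ is a
	colimit over $B\Gamma$, and hence is compactifiable by Corollary \ref{cor:colimits}. We do not need
	to assume that the action extends to a compactification of $\B$. For $\Gamma=\ZZ$, this applies to
	the orbit category of any autoequivalence of $\B$.
\end{exa}

\subsection{Cancellation}

\begin{prop}\label{prop:cancel}
	Let $\Cc$ be of finite type and let $\D$ be smooth and proper. If $\Cc\otimes\D$ is compactifiable,
	then
	\[
		\chi(P,Q)\cdot\ob(\Cc)=0
	\]
	for all $P,Q\in\D$, where $\chi$ is the Euler form of $\D$.
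\end{prop}
\begin{proof}
	Let $q$ be a compactification of $\Cc\otimes\D$. Define $p,p'\colon\Cc\otimes\D\to\Cc$ by tensoring
	$\id_{\Cc}$ with the functors $\Hom(P,-)$ and $\Hom(-,Q)^{\vee}$ from $\D$ to $\Perf(k)$,
	respectively. The right adjoint of $p'$ is $X\mapsto X\otimes Q$. Since $q_!q^*\simeq\id$, we obtain
	\[
		(pq)_!(p'q)^*\simeq p_!p'^*\simeq\Delta_{\Cc}\otimes\Hom(P,Q).
	\]
	Thus $\chi(P,Q)[\Delta_{\Cc}]\in K_0^{\mathrm{sp}}(\Cc^e)$.
\end{proof}

\begin{cor}
	Let $\Cc$ be of finite type and let $Y$ be a smooth proper $k$-scheme with a zero-cycle of degree
	one. If $\Cc\otimes\Perf(Y)$ is compactifiable, then so is $\Cc$. In particular, $\Cc$ is
	compactifiable if it becomes so over two finite separable extensions of $k$ of coprime degrees.
\end{cor}
\begin{proof}
	For a closed point $y\in Y$, the number $\chi(\mathcal{O}_Y,\mathcal{O}_y)$ is the degree of $y$. Hence
	$\ob(\Cc)=0$ by Proposition \ref{prop:cancel}, and Theorem \ref{thm:criterion} applies. For the
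	second claim, let $Y$ be the disjoint union of the spectra of the two extensions, and note that a
	smooth and proper category over a finite separable extension of $k$ is smooth and proper over $k$.
\end{proof}

Properness of $Y$ is essential here. By Proposition \ref{prop:torus}, the category
$\Cc\otimes\Perf(\mathbb{G}_m)\simeq\Cc[t^{\pm1}]$ is compactifiable for every $\Cc$ of finite type.

\subsection{Failure of weak factorization}\label{subsec:factorization}

In characteristic zero, any two smooth compactifications of a variety are connected by a sequence of
blow-ups and blow-downs with smooth centers in the boundary \cite{AKMW02}. The categorical analog of
this statement is false, even for the following generous notion of blow-down.

\begin{defi}
	Let $q\colon\X\to\Cc$ and $q'\colon\X'\to\Cc$ be compactifications. A {\em blow-down} from $q'$ to
	$q$ is a functor $p\colon\X'\to\X$ with $qp\simeq q'$, such that the counit $p_!p^*\to\id$ is an
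	equivalence.
\end{defi}

The derived pushforward along a blow-up with smooth center in the boundary is an example.

\begin{lem}\label{lem:blowdown}
	Compactifications which are related by a blow-down are $K$-equivalent.
\end{lem}
\begin{proof}
	We have $q'\preceq q$ by definition. For $X\in\X$, the $\X'$-module $p^*X=\Hom(p(-),X)$ takes values
	in $\Perf(k)$, because $\X$ is proper. Since $\X'$ is smooth, it follows that $p^*X\in\X'$. Thus
	$p^*$ restricts to a functor $s\colon\X\to\X'$ with $ps\simeq\id$, and $q\simeq q's$.
\end{proof}

\begin{cor}
	Let $\Cc=\Perf(\mathbb{A}^1_k)$. For every $n\geq0$, there is a smooth compactification
	$q_n\colon\X_n\to\Cc$ such that the image of $K_0(\X_n)\to K_0(\Cc)\cong\ZZ$ is $n\ZZ$. No two of
	these compactifications are connected by a zigzag of blow-downs.
\end{cor}
\begin{proof}
	The algebra $k[z]$ is a finite cell algebra, so $\Cc$ is of finite type. The diagonal is the cone of
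	the endomorphism $z-z'$ of the free module $k[z,z']$, and hence $[\Delta_{\Cc}]=0$. By Theorem
	\ref{thm:main}, every functor to $\Cc$ with smooth and proper source is $K$-equivalent to a
	compactification. Let $q_n$ be a compactification which is $K$-equivalent to the object
	$k[z]^{\oplus n}\colon\Perf(k)\to\Cc$. Functors which are $K$-equivalent have the same image in
	$K_0(\Cc)$, so the image for $q_n$ is $n\ZZ$. The last claim follows from Lemma \ref{lem:blowdown}.
\end{proof}

We do not know whether, conversely, $K$-equivalent compactifications are always connected by a zigzag
of blow-downs.

\end{document}
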